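\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ov}{\overline}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\Aff}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\calO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\hH}{\widehat H}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
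\DeclareMathOperator{\MW}{MW}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Sym}{Sym}

\title[Distinguishing curves and torsors]{Distinguishing curves and torsors by finite splitting fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how far a variety over a number field is determined by the finite extensions over which it has a point. Torsors for an abelian variety are determined up to endomorphisms, which answers a question of Mazur and Rubin. A curve of genus at least two is determined up to isomorphism once the Mordell--Weil sieve shows that it has no rational point. We also prove that a nonconstant family of curves of genus at least two over a curve has a section whenever all its closed fibres have rational points. For such families this answers a question of Graber, Harris, Mazur and Starr.
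\end{abstract}

\maketitle

\section{Introduction}

By a theorem of Amitsur \cite{Ami}, two Brauer classes with the same splitting fields generate the same subgroup. The proof uses the function field of a Severi--Brauer variety, and it is natural to ask what survives when only finite extensions are allowed. Krashen and McKinnie \cite{KM} showed, among other things, that finite splitting fields determine a quaternion algebra over $\Q(t)$. Chernousov, Rapinchuk and Rapinchuk \cite{CRR} later showed that they determine a division algebra over any finitely generated field up to finitely many choices. Behind these results lies a question about arbitrary varieties. If $Y$ has a point over the residue field of every closed point of $X$, must it have a point over the function field of $X$?

For Severi--Brauer varieties over a number field the answer is no, since a finite extension sees only the orders of the local invariants. We show that the answer over a number field is yes when $Y$ is a torsor for an abelian variety. It is also yes when $X$ and $Y$ are curves and $Y$ is shown to have no rational point by the Mordell--Weil sieve. Finally we let $Y$ vary with the point of $X$, and obtain a form of Hilbert's irreducibility theorem for curves: a nonconstant one-parameter family of curves of genus at least two with no section has infinitely many closed fibres with no rational point. We assume no conjecture, and in particular not the finiteness of Tate--Shafarevich groups.

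The question for families was raised by Graber, Harris, Mazur and Starr \cite{GHMS1,GHMS2}, who call a morphism \emph{arithmetically surjective} if it is surjective on points over every finite extension. We know of no earlier general result on it for fibres of genus at least two. Mazur and Rubin \cite[Question 1.9]{MR} asked whether a curve is determined geometrically by the residue fields of its closed points, and proved this in genus zero. Kim and Yu \cite{KY} have found counterexamples among elliptic curves, and Viray and Vogt \cite{VV} have found restrictions on the ramification of these residue fields. Corollary~\ref{main cor}(2) gives a positive answer for a class of curves which should contain all pointless curves of genus at least two. Corollary~\ref{main cor}(1) settles a second question of Mazur and Rubin \cite[\S2.3]{MR}, on torsors. We do not treat nonconstant families of genus one, nor the first question of Mazur and Rubin for curves having a rational point.

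The difficulty is that the points given on different fibres need not be related to each other. Our main new technique shows that their Selmer classes can nevertheless be replaced by compatible ones (Proposition~\ref{compatible}). We view finitely many closed points as a nodal curve on an arithmetic surface, and smooth the nodes. This turns any incompatibility into a Brauer--Manin obstruction on some other fibre. Moving zero-cycles along an auxiliary curve is familiar from work such as \cite{CT}. The gluing of compatible classes follows ideas of Wiesend \cite{Wie,KS}, and the last step follows the pattern of \cite{PV,CV}.

\section{Statement of main results}

Throughout, $k$ is a number field. Varieties, and in particular curves, are smooth and geometrically connected. The residue field of a closed point $x$ is $\kappa(x)$.

\begin{defn}
A finite extension $L/k$ \emph{splits} a variety $Y$ if $Y(L)\neq\emptyset$. We write $X\equiv Y$ if $X$ and $Y$ have the same finite splitting fields. For a projective curve $Y$ of positive genus, $\MW(Y)$ is the intersection of $\prod_v Y(k_v)$ with the closure of $\Pic^1_Y(k)$ in $\prod_v\Pic^1_Y(k_v)$. Here $v$ runs over the finite places.
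\end{defn}

\begin{thm}\label{main 1}
Let $X$ and $Y$ be projective varieties over $k$ such that every finite splitting field of $X$ splits $Y$. Then there is a $k$-morphism $X\to Y$ in each of the following cases:
\begin{enumerate}
\item $Y$ is a torsor for an abelian variety;
\item $X$ and $Y$ are curves, $Y$ has genus at least $2$, and $\MW(Y)=\emptyset$.
\end{enumerate}
\end{thm}

\begin{rem}
The set $\MW(Y)$ is empty if $Y(k_v)=\emptyset$ for some finite place $v$, or if $\Pic^1_Y(k)=\emptyset$. It is expected to be empty whenever $Y(k)$ is; see \cite{Poo,Sto}. If $Y(k)\ne\emptyset$, there is of course a constant morphism $X\to Y$.
\end{rem}

\begin{cor}\label{main cor}
\begin{enumerate}
\item Two torsors for an abelian variety $J/k$ have the same finite splitting fields if and only if their classes generate the same $\End_k(J)$-submodule of $H^1(k,J)$.
\item Let $Y$ be a projective curve of genus at least $2$ with $\MW(Y)=\emptyset$. Every projective curve $X$ with $X\equiv Y$ is $k$-isomorphic to $Y$.
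\end{enumerate}
\end{cor}

\begin{proof}
There is a morphism of varieties from a torsor of class $\alpha$ to one of class $\beta$ exactly when $\beta=\phi_*\alpha$ for some $\phi\in\End_k(J)$. This gives (1). In (2) we obtain a morphism $X\to Y$, which is nonconstant as $Y(k)=\emptyset$. Thus $X$ has genus at least $2$. The set $\MW(X)$ maps to $\MW(Y)$, so it is empty, and there is also a nonconstant morphism $Y\to X$. Both have degree one by Riemann--Hurwitz.
\end{proof}

We call a scheme over $X$ \emph{constant} if it is isomorphic to $Y_0\times_kX$ for some $Y_0/k$.

\begin{thm}\label{main 2}
Let $X$ be a curve over $k$, and let $Y\to X$ be a nonconstant smooth projective family of curves of genus at least $2$. If $Y_x(\kappa(x))\ne\emptyset$ for all but finitely many closed points $x\in X$, then $Y\to X$ has a section.
\end{thm}

We need some notation for the proofs. A \emph{local field} will be a finite extension $E$ of some $k_v$, with $v$ finite. For an abelian group $G$ put $G^\wedge=\varprojlim G/nG$. For an abelian scheme $A$ over $T$ put
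\[\hH(T,A)=\varprojlim_n H^1(T,A[n]),\]
using flat cohomology. The Kummer sequence gives an inclusion $A(T)^\wedge\subset\hH(T,A)$. The quotient embeds in the Tate module of $H^1(T,A)$, so it is torsion free. For a local field $E$ we have $A(E)=A(E)^\wedge\subset\hH(E,A)$.

\begin{defn}
Let $A$ be an abelian scheme over a curve $X$, and $Y\subset A$ a closed subscheme. A \emph{cohomological section} of $Y$ is a class $\tau\in\hH(X,A)$ such that $\tau(x)\in Y_x(E)$ for every local field $E$ and every $x\in X(E)$.
\end{defn}

Let $Y\to X$ be a smooth projective family of curves of genus at least $2$. After shrinking $X$, choose a connected finite \'etale Galois cover $X_1\to X$, with constant field $k_1$, and a section of $Y_{X_1}$. This embeds $Y_{X_1}$ in its Jacobian $J$, and so embeds $Y$ in the Weil restriction $A=R_{X_1/X}J$. (This device is attributed to Poonen in \cite{CV}.) If $Y$ is isotrivial, we require $Y_{X_1}$ and the section to be constant over $k_1$. If $Y$ is constant, we also take $X_1=X_{k_1}$, so that $A$ is constant. We call $Y\subset A$ a \emph{standard embedding}.

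The main theorems rest on the following two results.

\begin{thm}[Make a cohomological section]\label{exists}
Let $A$ be an abelian scheme over an affine curve $X$, and let $Y\subset A$ be a closed subscheme with $Y_x(\kappa(x))\neq\emptyset$ for all closed points $x$. Then $Y$ has a cohomological section. If $A$ is constant, it has one in $A(X)^\wedge$.
\end{thm}

\begin{thm}[Make it algebraic]\label{algebraic}
Let $\tau$ be a cohomological section of a family $Y\to X$ of curves of genus at least $2$, in a standard embedding. Then either $Y\to X$ has a section, or $Y$ is constant and $\tau$ vanishes on $X_{\ov k}$.
\end{thm}

These are proved in Sections~\ref{sec matching} and~\ref{sec algebraic}. We first deduce the main theorems from them and from the specialization lemmas of Section~\ref{sec special}.

\begin{proof}[Proof of Theorem~\ref{main 2}]
Shrinking $X$ affects neither constancy nor the existence of a section. So we may take a standard embedding and apply Theorems~\ref{exists} and~\ref{algebraic}.
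\end{proof}

\begin{proof}[Proof of Theorem~\ref{main 1}]
Let $P=Y$ in case (1) and $P=\Pic^1_Y$ in case (2). It is a torsor for an abelian variety $J$. A point of $Y$ over a finite Galois extension $k_1$ embeds $P$ in $A=R_{k_1/k}J_{k_1}$ as a coset of $J$. Thus $P=q^{-1}(c)$, where $q:A\to A'=A/J$ and $c\in A'(k)$. Morphisms $X\to P$ are the elements $f$ of the finitely generated group $A(X)$ with $qf=c$. By Lemma~\ref{reduce to curve}, applied to $A\times A'$, we may assume in case (1) too that $X$ is a curve. In both cases we may replace $X$ by an affine open subset.

Theorem~\ref{exists} gives a cohomological section $\tau\in A(X)^\wedge$ of $Y\times X$. The class $q\tau-c$ vanishes at all local points. By Lemma~\ref{places} it vanishes at all closed points, and by Lemma~\ref{hilbert}(1), applied to its $A'[n]$-torsors, it is zero. Completion is exact on finitely generated abelian groups, and such groups embed in their completions. Hence $c\in qA(X)$, which proves (1).

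In case (2), suppose that there is no morphism $X\to Y$. By Theorem~\ref{algebraic}, $\tau$ vanishes on $X_{\ov k}$. Let $J_X$ be the Jacobian of the completion of $X$. The group $A(X)/A(k)$ embeds in $\Hom(J_X,A)$, whose completion acts faithfully on Tate modules. Therefore $\tau\in A(k)^\wedge$. As before, $q\tau=c$ gives a point $a\in P(k)$, and $\tau-a\in J(k)^\wedge$. So the local components $(\tau_v)$ lie in the closure of $P(k)$. Choosing $E/k_v$ with $X(E)\ne\emptyset$, we see that $\tau_v\in A(k_v)\cap Y(E)=Y(k_v)$. This contradicts $\MW(Y)=\emptyset$.
\end{proof}

\section{Distinguishing cohomology classes via specialization}\label{sec special}

The first two statements are variants of results in \cite[\S3]{Sto}, \cite{PV} and \cite{CV}. The argument with weights is Serre's \cite{Ser1}.

\begin{lem}[Distinguish classes at places]\label{places}
Let $A$ be an abelian variety over a global field $F$, and let $\xi_1,\dots,\xi_r\in\hH(F,A)$ be nonzero. There are primes $\ell_1,\dots,\ell_r$ and infinitely many places $w$ such that, for every $i$, the $\ell_i$-primary component of $\xi_i$ is nonzero over $F_w$.
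\end{lem}

\begin{proof}
Replace $\xi_i$ by a nonzero $\ell_i$-primary component. If $\xi_i$ is nonzero over $F^s$, it is nonzero over every $F_w$, since $F_w/F$ is separable. We may discard such classes. The others lie in $H^1(F,T_i)$, where $T_i$ is the $\ell_i$-adic Tate module of $A(F^s)$, and $H^1(F_w,T_i)$ injects into $\hH(F_w,A)$. A torsion class comes from a torsion point of $A(F)$, and survives at every finite place. So we may assume that each $\xi_i$ is nonzero in $H^1(F,V_i)$, where $V_i=T_i\otimes\Q$.

Let $H$ be the kernel of the Galois action on $\prod T_i$. We claim that each homomorphism $\xi_i|_H$ is nonzero. Suppose not. The automorphism groups of the Tate modules at primes other than $\ell_i$ have open subgroups of order prime to $\ell_i$. Hence the cocycle $\xi_i$ factors through the Galois image $G\subset\operatorname{GL}(V_i)$, an $\ell_i$-adic Lie group. Take a Frobenius element $\varphi\in G$ whose eigenvalues are Weil numbers of absolute value $q^{1/2}>1$. Changing $\xi_i$ by a coboundary, we may assume $\xi_i(\varphi)=0$. Then $\xi_i(\varphi g\varphi^{-1})=\varphi\xi_i(g)$. The derivative of $\xi_i$ thus intertwines $\operatorname{Ad}\varphi$ and $\varphi$, which have no common eigenvalue. So $\xi_i$ vanishes on an open subgroup, and its class in $H^1(G,V_i)$ is zero. This proves the claim.

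As the $T_i$ are torsion free, there are $h\in H$ and $s\geq1$ with $\xi_i(h)\notin\ell_i^sT_i$ for all $i$. The actions and cocycles modulo $\ell_i^s$ factor through a finite Galois group. The places whose Frobenius in that group is $h$ have the required property.
\end{proof}

\begin{cor}\label{finite}
Let $Z\subset A$ be a finite subscheme, and let $\xi\in\hH(F,A)$ satisfy $\xi_w\in A(F_w)$ for almost all $w$. Assume that, for almost all $w$, the point $\xi_w$ lies on $Z$. If $F$ is a number field, it is enough to assume that $\xi_w$ has the same reduction as a point of $Z(\ov{F_w})$. Then there is $z\in Z(F)$ such that $\xi_w=z$ at each finite place with $\xi_w\in A(F_w)$.
\end{cor}

\begin{proof}
Choose a finite Galois extension $F'$ with $Z(F')=Z(F^s)$, and apply Lemma~\ref{places} over $F'$ to the classes $\xi-z$, for $z\in Z(F')$. One of them must be zero. For the weaker assumption, use that the kernel of reduction at a place over $p$ is a pro-$p$ group. This point $z$ is fixed by almost all decomposition groups, so it is $F$-rational.
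\end{proof}

Let $M$ be a finite Galois module over a number field $F$. We call a class in $H^1(F,M)$ \emph{negligible} if it vanishes at a set of places of density one. By Chebotarev's theorem it is then inflated from $\Gal(F(M)/F)$, and is trivial on every cyclic subgroup. So negligible classes form a finite group, vanish at all places where $M$ is unramified, and are zero if $M$ is constant. They are preserved by corestriction.

Let $Q$ be the quadric $u_1^2+\dots+u_4^2=-1$ over $\Z[1/2]$. It has no real points. It has points over all local fields, and integral points at odd places. Over a totally imaginary number field it has points and satisfies weak approximation.

\begin{lem}\label{hilbert}
Let $X$ be a curve over $k$.
\begin{enumerate}
\item A finite morphism $Z\to X$ with a rational point in almost every closed fibre has a section.
\item Let $X''\to X$ be a connected finite \'etale cover, and let $x_v\in X(k_v)$ be given at finitely many finite places $v$. There are a totally imaginary field $F$ and $x\in X(F)$ such that $X''_x$ is connected, and such that each $v$ has an extension $w$ with $F_w=k_v$ at which $x$ is as close as we like to $x_v$.
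\end{enumerate}
\end{lem}

\begin{proof}
For (1), choose a nonconstant rational function on $X$. By Hilbert's irreducibility theorem, the reduced components of $Z$ dominating $X$ all have integral fibres over infinitely many of its values in $k$. One of these components must have degree one over $X$.

For (2), choose a dense open subset of $X\times Q$ which is finite \'etale over an open subset of $\Aff^4$. Lift small perturbations of the $x_v$ to it. Approximate their images by a point $t\in\Aff^4(k)$ whose fibre in $X''\times Q$ is connected. The fibre of $t$ in $X\times Q$ is the required $\Spec F$.
\end{proof}

\begin{lem}[Make the source a curve]\label{reduce to curve}
Let $X$ be a variety of dimension $d\ge1$ and $A$ an abelian variety over $k$. There is a curve $C\subset X$, locally closed, such that $A(X)\to A(C)$ is bijective.
\end{lem}

\begin{proof}
Shrinking $X$ does not change $A(X)$. By a general projection we may assume that $X$ is a family of curves over an open subset $B\subset\Aff^{d-1}$, whose smooth completions have a relative Jacobian $J$. Put $K=k(B)$. For $t\in B(k)$ we have compatible exact sequences
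\[0\to A(k)\to A(X)\to\Hom_K(J_K,A_K),\qquad 0\to A(k)\to A(X_t)\to\Hom_k(J_t,A).\]
The cokernel at the end of the first is killed by the degree $e$ of any closed point of $X_K$. Specialization of homomorphisms is injective with torsion free cokernel. For $t$ outside a thin set, the Galois groups of $K$ and $k$ have the same image on $T_\ell J\oplus T_\ell A$ \cite[\S10.6]{Ser2}. Then specialization is bijective, by Faltings's isogeny theorem \cite{FW}. Thus $eA(X_t)\subset A(X)\subset A(X_t)$.

Each of the finitely many nonzero classes in $A(X)/e$ defines a finite \'etale cover of $X$ with no section. For $t$ outside another thin set, the connected components of these covers stay connected over $X_t$. Then $A(X)/e\to A(X_t)/e$ is injective. Every element of $A(X_t)$ therefore differs from one of $A(X)$ by a torsion element, which lies in $A(k)$.
\end{proof}

\section{Matching Selmer classes via auxiliary curves}\label{sec matching}

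In this section $Y\subset A\to X$ are as in Theorem~\ref{exists}. Fix $n\geq2$. Choose a finite set $S$ of places, containing those dividing $2n\infty$, such that $X$ extends to a smooth affine scheme $\mc X$ over $\calO=\calO_{k,S}$ and $A$ extends to an abelian scheme over $\mc X$.

By a \emph{point} $x$ we mean here a totally imaginary finite extension $F_x/k$ together with an element of $X(F_x)$. We write $\Sel_n(A_x)\subset H^1(F_x,A_x[n])$ for its Selmer group, which is finite. A place $w$ of $F_x$ is \emph{good} if it is not above $S$, is unramified over $k$, and $x$ is integral at $w$. A \emph{congruence} between good places $w$ of $x$ and $w'$ of $x'$ is an identification over $k$ of the two completions with one local field $E$, under which $x$ and $x'$ have the same reduction. It identifies the unramified modules $A_x[n]$ and $A_{x'}[n]$ over $E$.

A \emph{configuration} is a finite family of points $x_j$, with repetitions allowed, together with finitely many congruences $(w,w')$, called \emph{nodes}. We put $F=\prod F_{x_j}$, and require that no place of $F$ occur twice in the nodes.

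\subsection{Make a curve}

Let $U$ be a smooth affine scheme of pure dimension one over a field of characteristic zero. Let $\ov U$ be its smooth completion and $\partial U$ the reduced boundary. For divisors on $U$ we write $D\sim D'$ if $D-D'=\dv(h)$ with $h=1$ on $\partial U$. Finite pushforward preserves this relation. If $U$ is geometrically connected and has a rational point, the classes of degree zero are the rational points of the generalized Jacobian, a semiabelian variety.

We can \emph{move} any divisor $D$ which has large degree on every component. That is, $D$ is equivalent to a reduced effective divisor which avoids a given finite set, and whose geometric points have distinct images under a given finite morphism. Indeed, by Riemann--Roch, a section of $\calO(D)$ can be prescribed arbitrarily on the union of $\partial U$ and any geometric subscheme of $U$ of length two. A general section equal to $1$ on $\partial U$ then has such a divisor.

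For a homomorphism $e:\mu_m\to M$ and a unit $a$, we write $e_*(a)$ for the image of the Kummer class of $a$.

\begin{lem}[Put the configuration on a curve]\label{curve}
Fix a configuration. Let $m>1$ be a power of $n$, let $\mc M$ be a finite \'etale commutative group scheme over $\mc X$ killed by $m$, and let $\delta\in H^1(F,\mc M)$. Suppose that at each node
\[\delta_w=e_*(\pi)=-\delta_{w'}\]
for some uniformizer $\pi$ of $E$ and some $e:\mu_m\to\mc M$ over $E$. Then there are a smooth affine $k$-scheme $U$ of pure dimension one without real points, a morphism $U\to X$, an $\mc M$-torsor $\rho:U'\to U$ with class $\theta$, and a closed immersion $z:\Spec F\to U$ over $X$, such that
\begin{enumerate}
\item $\theta|_z=\delta$;
\item for each node $(w,w')$ above $v$, the corresponding closed points of $U_{k_v}$ satisfy $z_w+z_{w'}\sim\rho_*D'$ for some divisor $D'$ on $U'_{k_v}$.
\end{enumerate}
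\end{lem}

\begin{proof}
We first build a parameter space. Let $R$ be the Weil restriction of $\Gm$ along the Cartier dual of $\mc M$. Then $\mc M\subset R$, and $R\to T=R/\mc M$ is an $\mc M$-torsor, with class $\theta_0$. By Hilbert's Theorem 90, over a field, $\theta_0$ identifies $H^1(\mc M)$ with the points of $T$ modulo those of $R$. Next let $\Lambda=\underline{\Hom}(\mu_m,\mc M)$, and put
\[V^*=R_{\Lambda/\mc X}\Gm\subset V=R_{\Lambda/\mc X}\Aff^1.\]
Push the Kummer torsor of $V^*$ along the map $R_{\Lambda/\mc X}\mu_m\to\mc M$ given by $(\zeta_e)\mapsto\sum e(\zeta_e)$, and call the class $\theta_1$. Finally set
\[\mc W=(V\times_{\mc X}T)\times_\calO Q\times_\calO\Aff^r\]
with $r$ large. The class $\theta=\theta_0+\theta_1$ is defined on the open subset $\mc W^*$ lying over $V^*$.

We choose the four coordinates of $z\in\mc W^*(F)$ by weak approximation. At a node, the point $e$ of $\Lambda$ splits off a factor, so that $V=\Aff^1\times V'$. Let $t$ be the coordinate on this factor. Choose $f\in V^*(F)$ close to $(\pi,1)$ at $w$ and to $(\pi^{2m-1},1)$ at $w'$, for every node. Then $\delta-\theta_1(f)$ vanishes at all places in the nodes. By approximation on $R$, it is represented by a point of $T(F)$ reducing to $1$ at these places. Choose a point of $Q(F)$ which is integral at both places of each node, with the same reduction. Choose the last coordinate to be a closed immersion $\Spec F\to\Aff^r$ with the following properties above each place of $k$ lying under a node. It is integral, its reductions generate the residue fields, the two places of a node give the same reduction, and otherwise distinct places have distinct images in $\Aff^r_\calO$. Now $\theta|_z=\delta$.

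Let $I$ be the ideal of the closure of $z$ in the affine scheme $\mc W$. Each node determines a closed point $p\in\mc W$, with
\[\widehat\calO_{\mc W,p}=\calO_E[[t,u_1,\dots,u_d]].\]
Here the closure of $z$ consists of exactly two $\calO_E$-sections. On them $t$ takes values $a,a'$ with $a/\pi\equiv a'/\pi^{2m-1}\equiv1$ modulo $\pi$. As $a-a'$ is a uniformizer, we can subtract linear polynomials in $t$ from the $u_i$ to make them vanish on both sections. By the Chinese remainder theorem there are $g_1,\dots,g_d\in I$ with $g_i\equiv u_i$ modulo $\m_pI$ at every such $p$.

We may also assume that the $dg_i$ are independent along $z$. To arrange this, take $g_i'\in I$ with that property, and add $\lambda g_i'$ to $g_i$, for a general integer $\lambda$ lying in all the $\m_p$. Let $U\subset\mc W^*_k$ be the locus where the $g_i$ vanish and the $dg_i$ are independent. It is smooth, quasi-affine of dimension one, and hence affine. It contains $z$, and it has no real points because it maps to $Q$.

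It remains to prove (2). We have $\widehat\calO_{\mc W,p}/(g_1,\dots,g_d)=\calO_E[[t]]$. This gives a morphism
\[\Delta=\Spec\calO_E[[t]][1/\pi t]\longrightarrow U_E.\]
By Hensel's lemma, $\theta|_\Delta=e_*(t)$. For nonzero $c\in\pi\calO_E$, let $P_c\in U(E)$ be the point $t=c$. Then $P_a$ and $P_{a'}$ are the two points of the node. For $b=\pi^m$ we have $\theta(P_b)=0$, so $P_b$ lifts to $U'(E)$.

Let $N=\deg\rho$, which is a unit in $\calO_E$. The scheme $\Delta$ is geometrically connected, so it maps to a geometrically connected component of $U_E$. Let $G$ be the generalized Jacobian of that component. Map $\Delta$ to $G$ using the base point $P_b$, and pull back multiplication by $N$ to get $\xi\in H^1(\Delta,G[N])$. The rings $\calO_{E'}[[t]]$ are factorial, so $H^1(\Delta_{\ov E},\mu_N)$ is free over $\Z/N$ on the class of $t$. Thus $\xi$ is the sum of a constant class and $\epsilon_*(t)$, for some $\epsilon:\mu_N\to G[N]$ over $E$. It follows that
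\[\xi(P_a)+\xi(P_{a'})-2\xi(P_b)=\epsilon_*(aa'/b^2)=0,\]
since $aa'/b^2\equiv1$ modulo $\pi$. Hence $P_a+P_{a'}\sim2P_b+ND$ for some divisor $D$. Both $P_b$ and $ND=\rho_*\rho^*D$ come from $U'_E$. Pushing forward to $U_{k_v}$ gives (2).
\end{proof}

\subsection{Make compatible}

When $A=A_0\times X$ is constant, we call a class in $H^1(k,A_0[n])$ \emph{nearly rational} if it differs from an element of $A_0(k)/n$ by a negligible class.

\begin{lem}[Make the classes agree at the nodes]\label{agree}
Fix a configuration and a finite set $\Pi$ of finite places of $F$ not occurring in the nodes. There is $\sigma\in\prod_j\Sel_n(A_{x_j})$ such that $\sigma_w=\sigma_{w'}$ at every node, and $\sigma_w$ is the class of a point of $Y$ over $F_w$ for every $w\in\Pi$. If $A$ is constant, we may also arrange that $\cores_{F/k}\sigma$ is nearly rational.
\end{lem}

\begin{proof}
If $A=A_0\times X$, choose a finite set $\Omega$ of finite places of $k$, lying under no node, such that only negligible elements of $\Sel_n(A_0)$ vanish on $\Omega$. Enlarge $\Pi$ to contain all places above $\Omega$. For $v\in\Omega$, choose a finite extension $E_v/k_v$ killing the finite group $H^1(k_v,A_0^\vee)[n]$. By Tate duality, $\Tr A_0(E_v)\subset nA_0(k_v)$. At all other places, or if $A$ is not constant, put $E_v=k_v$.

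Consider the homomorphism of finite groups
\[\lambda:\prod_j\Sel_n(A_{x_j})\longrightarrow\prod_{w\in\Pi}A(F_w)/n\ \times\prod_{\text{nodes}}H^1_{\rm nr}(E,A[n]),\qquad\sigma\mapsto\bigl((\sigma_w),(\sigma_w-\sigma_{w'})\bigr).\]
Let $\psi_1,\dots,\psi_r$ be the characters which kill its image. We seek points $y_w$ of $Y$ such that
\begin{equation}\label{goal}
\psi_i\bigl((y_w)_{w\in\Pi},0\bigr)=0\qquad\text{for all }i.
\end{equation}

We use the exactness of the Cassels--Poitou--Tate sequence \cite[I.6]{Mil}
\[H^1(F,A^\vee[n])\to\bigoplus_w\Hom(A(F_w)/n,\Q/\Z)\to\Hom\Bigl(\prod_j\Sel_n(A_{x_j}),\Q/\Z\Bigr).\]
It gives classes $\delta_i\in H^1(F,A^\vee[n])$ whose local pairings are as follows. At $w\in\Pi$ the pairing is the corresponding component of $\psi_i$. At the two places of a node it is the corresponding component and its negative. Elsewhere it is zero.

Put $B=(A^\vee)^r$ and $\delta=(\delta_i)\in H^1(F,B[n])$. At a node, $\delta_w+\delta_{w'}$ is orthogonal to the unramified classes, so it is unramified. Hence, modulo unramified classes, $\delta_w=e_*(\pi)=-\delta_{w'}$ for some $e$. Unramified classes come from the finite group of points of $B$ over the residue field. They therefore die in $H^1(E,B[m])$ for a large power $m$ of $n$. Passing to $B[m]$ does not change the local pairings. We may now apply Lemma~\ref{curve} with $\mc M=B[m]$, obtaining $U$, $\rho$, $z$ and $\theta=(\theta_i)$. Discard the components of $U$ which miss $z$.

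Choose a finite set $S_1\supset S$ containing the places under $\Pi$ and under the nodes. Take it so large that, over $\calO_{k,S_1}$, the curve $\ov U$ has a smooth projective model $\ov{\mc U}$ with the following properties. The complement $\mc U$ of the closure of $\partial U$ contains the closure of $z$, it maps to $\mc X$, and $\theta$ extends to it.

Put $D=(1+s)z$, where $s$ is large and sufficiently divisible. For a finite place $v\in S_1$, let $z^v$ be the sum of the $z_w$ with $w\mid v$ not in a node. By Lemma~\ref{curve}(2), $D-z^v$ is equivalent to the pushforward of a divisor on $U'_{E_v}$ having large degree on every component. Moving that divisor, we obtain a function $h_v$, equal to $1$ on the boundary, with
\[D+\dv(h_v)=z^v+\omega_v.\]
Here the right side is reduced and effective, and each point of $\omega_v$ lifts to $U'_{E_v}$ without extending its residue field.

By strong approximation, choose $h$ with $h-1\in H^0(\ov{\mc U},\calO(D-\partial U))$ and with $h$ close to every $h_v$. Let $b=D+\dv(h)$. The closure of $b$ lies in $\mc U$, since $h=1$ on the closure of $\partial U$. By the implicit function theorem, $b=\Spec L$ for an \'etale $k$-algebra $L$. Moreover, the points of $b_{k_v}$ correspond to those of $z^v+\omega_v$, are close to them, and have the same residue fields.

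By the hypothesis on $Y$, there is a point $y\in Y(L)$ lying over $b\to X$. Global reciprocity gives
\[\sum_u\langle\theta_i(b)_u,y_u\rangle=0,\]
where $u$ runs over the places of $L$. There are no real places. The terms outside $S_1$ vanish because both classes are unramified. The terms near $\omega_v$ vanish because $\theta$ does. Only the places near the points $z_w$ of the $z^v$ remain.

Now let $h$ run through a sequence tending to the $h_v$. As $Y$ is proper over $X$, we may assume that the points $y_u$ at the remaining places converge, to points $y_w$ of $Y$ over $z_w$. The pairing is locally constant, being the evaluation of a Brauer class on $A_U$. We conclude that $\sum_w\langle\delta_{i,w},y_w\rangle=0$, where only $w\in\Pi$ contribute. This is \eqref{goal}, so $((y_w),0)=\lambda(\sigma)$ for some $\sigma$.

Finally, suppose $A$ is constant and $v\in\Omega$. The fields $L_u$ near $\omega_v$ contain $E_v$. So for $h$ far enough along the sequence,
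\[\Tr_{L/k}y\equiv\sum_{w\mid v}\Tr_{F_w/k_v}y_w\pmod{nA_0(k_v)}.\]
Thus the Selmer class $\cores_{F/k}\sigma-\Tr_{L/k}y$ vanishes on $\Omega$, and is negligible.
\end{proof}

From now on we fix a point $x_0$, independent of $n$.

\begin{prop}[Make all the classes compatible]\label{compatible}
One can choose $\sigma(x)\in\Sel_n(A_x)$ for all points $x$ so that
\begin{enumerate}
\item at every finite place $w$, $\sigma(x)_w$ is the class of a point of $Y_x$;
\item $\sigma(x)_w=\sigma(x')_{w'}$ for every congruence;
\item if $A$ is constant, $\cores_{F_{x_0}/k}\sigma(x_0)$ is nearly rational.
\end{enumerate}
\end{prop}

\begin{proof}
The Selmer groups are finite. By compactness, it suffices to satisfy (3) and finitely many instances of (1) and (2). We build a configuration, starting from $x_0$ and the points which occur in these instances. Call these the originals.

To \emph{attach a copy} of an original $x$, add another occurrence of $x$, and join it to the original by the identity congruence at finitely many good places. Choose these above places of $k$ which occur neither in the given instances nor in earlier nodes, and so that only negligible elements of $\Sel_n(A_x)$ vanish at all of them. Classes on $x$ and its copy which agree at these nodes differ by a negligible class. They therefore agree at all good places.

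For each given congruence, attach new copies of its two points, and make the congruence a node between the copies. Then attach more copies, until the number of occurrences is $1$ modulo $n$ for $x_0$ and $0$ modulo $n$ for every other original. Apply Lemma~\ref{agree}, taking for $\Pi$ the places of the originals in the given instances of (1). The classes on the originals satisfy the given conditions. Also $\cores_{F/k}\sigma$ and $\cores_{F_{x_0}/k}\sigma(x_0)$ differ by a negligible class, which gives (3).
\end{proof}

\subsection{Make global}

Fix classes $\sigma(x)$ as above, and put $M=A[n]$. If $x'$ is the point $x$ viewed over a larger field, then by (2), applied at the places of relative degree one,
\begin{equation}\label{restriction}
\sigma(x')-\res\sigma(x)\quad\text{is negligible.}
\end{equation}

\begin{lem}[Split all the classes by one cover]\label{bounded}
There is a connected finite \'etale Galois cover $X''\to X$, trivializing $M$, such that $\sigma(x)=0$ whenever $x$ lifts to $X''(F_x)$.
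\end{lem}

\begin{proof}
Choose a connected finite \'etale cover $X'\to X$ trivializing $M$. We may assume that its constant field $k'$ is totally imaginary, and that there is a point $o\in X'(k')$. Let $F/k'$ be finite. For a closed point $P\in X'_F$ put
\[\Sigma(P)=\cores_{\kappa(P)/F}\sigma(P)\in H^1(F,M),\]
and extend linearly to divisors. We claim that $D\sim0$ implies $\Sigma(D)=0$.

By moving, each closed point is equivalent to a difference of disjoint reduced effective divisors avoiding any given finite set. Doing this separately for each occurrence of a point in $D$, we reduce to $D=\dv(h)$, where $h$ is nonconstant with simple zeros and poles. The function $g=1/(1-h)$ has poles at all boundary points. Its fibres $D_t$, for $t\in F$, are thus divisors on $X'_F$, and $D=D_1-D_0$.

Spread out over a ring $\calO_{F,S'}$, in such a way that $D_0$ and $D_1$ are \'etale, the family $(D_t)$ is finite flat over $\Aff^1$ and maps to a model of $X'$ finite \'etale over $\mc X$, and $F/k$ is unramified outside $S'$. For $t\in\calO_{F,S'}$, the class $\Sigma(D_t)$ lies in the finite group of classes unramified outside $S'$. As $M$ is constant, there are disjoint nonempty finite sets $\Omega_0,\Omega_1$ of places outside $S'$, on each of which this group localizes injectively. Choose $t$ congruent to $0$ on $\Omega_0$ and to $1$ on $\Omega_1$. Above a place of $\Omega_i$, the places of $D_t$ and $D_i$ correspond by congruences. Proposition~\ref{compatible}(2) now gives $\Sigma(D_0)=\Sigma(D_t)=\Sigma(D_1)$, proving the claim.

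Choose a finite extension $k''/k'$ killing $\sigma(o)$. Map $X'_{k''}$ to its generalized Jacobian using $o$, and pull back multiplication by $n$. Let $X''$ be a Galois cover of $X$ dominating a component of the result. Suppose $x\in X'(F)$ lifts to $X''(F)$. Then $x-o\sim nD$ for some $D$, so $\sigma(x)=\Sigma(x)=\Sigma(o)$. This is zero by \eqref{restriction}, as $M$ is constant over $F$.
\end{proof}

\begin{lem}[Make them global]\label{global}
There is $\tau\in H^1(X,M)$ such that $\tau(x)-\sigma(x)$ is negligible for every point $x$.
\end{lem}

\begin{proof}
Put $\Gamma=\Gal(X''/X)$. We use only places of $k$ over which $X''$ extends to an \'etale $\Gamma$-cover of $\mc X$. Call $x$ \emph{inert} if $X''_x$ is connected. In that case Lemma~\ref{bounded} and \eqref{restriction} show that $\sigma(x)$ dies on $X''_x$. Hence $\sigma(x)=\tau_x(x)$ for some $\tau_x\in H^1(\Gamma,M)\subset H^1(X,M)$.

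Fix an inert point $x_1$ and put $\tau=\tau_{x_1}$. Choose finitely many good places of $x_1$, of degree one over distinct places of $k$, whose Frobenius classes exhaust $\Gamma$. Let $x$ be any point, and $w$ a good place of $x$ of degree one over yet another place of $k$. By Lemma~\ref{hilbert}(2), there is an inert point $x_2$ having places congruent to $w$ and to each of the chosen places of $x_1$. The latter congruences show that $\tau_{x_2}-\tau$ is trivial on every cyclic subgroup of $\Gamma$. The former then gives
\[\sigma(x)_w=\tau_{x_2}(x)_w=\tau(x)_w.\]
Such places $w$ have density one.
\end{proof}

It remains to let $n$ vary.

\begin{thm*}[\ref{exists}]
If $Y\subset A$ has a rational point in every closed fibre over the affine curve $X$, then it has a cohomological section. If $A$ is constant, it has one in $A(X)^\wedge$.
\end{thm*}

\begin{proof}
Let $\mc T_n$ be the set of $\tau\in H^1(X,A[n])$ with the following property. For each point $x$ there is a negligible class $\nu$ such that, at every finite place, $\tau(x)-\nu$ is the class of a point of $Y_x$. If $A$ is constant, require also that $\cores\tau(x_0)$ be nearly rational. By Proposition~\ref{compatible} and Lemma~\ref{global}, $\mc T_n$ is nonempty.

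It is also finite. Indeed, $\tau(x_0)$ lies in a finite set, and evaluation at $x_0$ has finite kernel. To see the latter, note that $H^1(X_{\ov k},A[n])$ is finite, that the classes dying there form $H^1(k,A[n](X_{\ov k}))$, and that this group maps to $H^1(F_{x_0},A_{x_0}[n])$ with finite kernel. We may therefore choose $\tau=(\tau_n)\in\varprojlim\mc T_n$.

For a fixed $x$, the admissible classes $\nu$ form an inverse system of nonempty finite sets. Take an element of the limit. Its $\ell$-primary component vanishes at all places of good reduction prime to $\ell$, so it is zero by Lemma~\ref{places}. Thus we can take $\nu=0$ for every $n$ and $x$. In the same way, $\cores\tau(x_0)\in A_0(k)^\wedge$ if $A=A_0\times X$.

Let $E$ be a local field. Consider the set of $x\in X(E)$ for which $\tau_n(x)$ is the class of a point of $Y_x(E)$. It is the image of the $E$-points of a proper $X$-scheme, namely the preimage of $Y$ in the $n$-covering of $A$ defined by $\tau_n$. So it is closed. It contains all points defined over totally imaginary number fields inside $E$, and these are dense. Hence it is all of $X(E)$. As $Y_x(E)$ is compact, $\tau$ is a cohomological section.

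Finally, suppose $A=A_0\times X$. The restriction of $\tau$ to $X_{\ov k}$ is a Galois equivariant homomorphism from $\pi_1(X_{\ov k})^{\rm ab}$ to the Tate module of $A_0$. By weights it kills the inertia groups at the boundary. By Faltings's isogeny theorem \cite{FW}, it is given by an element
\begin{equation}\label{linear part}
\phi\in\Hom_k(J_X,A_0)\otimes\widehat\Z.
\end{equation}
The map $A_0(X)\to\Hom_k(J_X,A_0)$ has finite cokernel. So $d\tau=g+\tau_0$ for some $d\ge1$, $g\in A_0(X)^\wedge$ and $\tau_0\in\hH(k,A_0)$. Evaluating at $x_0$ and corestricting shows that $[F_{x_0}:k]\tau_0\in A_0(k)^\wedge$. As $\hH(X,A)/A(X)^\wedge$ is torsion free, $\tau\in A(X)^\wedge$.
\end{proof}

\section{Obtaining sections from cohomological sections}\label{sec algebraic}

Let $\tau$ be a cohomological section of $Y\subset A$. A closed subscheme $Z\subset Y$, finite over $X$, \emph{captures} $\tau$ if the following holds for almost every closed point $x$. At almost every place $w$ of $\kappa(x)$, the point $\tau(x)_w$ has the same reduction as a geometric point of $Z_x$. In that case Corollary~\ref{finite} gives $Z_x(\kappa(x))\ne\emptyset$, and Lemma~\ref{hilbert}(1) shows that $Y\to X$ has a section. Our task is therefore to capture $\tau$.

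\begin{lem}[Capture in a product]\label{product}
Let $C$ be a projective curve of genus at least $2$, embedded in its Jacobian $J$ by a rational point. Let $\tau$ be a cohomological section of $C\times X$. Then either $\tau$ is captured, or it vanishes on $X_{\ov k}$.
\end{lem}

\begin{proof}
Define $\phi\in\Hom_k(J_X,J)\otimes\widehat\Z$ as in \eqref{linear part}, and suppose $\phi\neq0$. For a local field $E/k_v$, write $y:X(E)\to C(E)$ for the map $x\mapsto\tau(x)$. The class $\tau$ differs by a constant class from the composite of $\phi$ with an Abel--Jacobi map. Thus
\[y(x)-y(x')=\phi([x-x']).\]
Taking logarithms, we see that $y$ is analytic and that $y^*\omega=\phi^*\omega$ for every regular differential $\omega$ on $C_E$. Here $\phi^*$ is the linear map on regular differentials obtained from $\phi$ through $\widehat\Z\to\Z_p\subset k_v$.

Suppose $\phi^*=0$. Then the values of $y$ on $X(\ov{k_v})$ differ by torsion points. A curve of genus at least $2$ in its Jacobian contains only finitely many torsion points \cite{Ray}, so there are finitely many values. The group $\phi(J_X(\ov{k_v}))$ is then finite and divisible, hence zero. This forces $\phi=0$, contrary to our assumption.

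So $\phi^*\neq0$, and $y$ is nowhere locally constant. It therefore embeds $E(C)$ in the field of meromorphic germs at any $x\in X(E)$. Let $\omega,\omega'$ be nonzero regular differentials and $g=\omega'/\omega$. Then
\[y^*g=\frac{\phi^*\omega'}{\phi^*\omega}\qquad\text{and}\qquad y^*\Bigl(\frac{dg}{\omega}\Bigr)=\frac{d(y^*g)}{\phi^*\omega}\]
are rational functions on $X_E$. The functions $g$ and $dg/\omega$ generate $E(C)$. Indeed, the $g$ suffice unless $C$ is hyperelliptic. In that case they generate the field fixed by the involution, which changes the sign of $dg/\omega$. So near each point, $y$ agrees with a nonconstant morphism $X_E\to C_E$. By de Franchis's theorem there are finitely many such morphisms over $\ov E$, and they are all defined over $\ov k$. The union of their graphs captures $\tau$.
\end{proof}

For the next lemma we use the following theorem of Bright and Newton \cite[Theorem~A(1) and \S3]{BN}. Let $\mc V$ be smooth over $\calO_v$ with geometrically integral fibres. If $\beta\in\Br(\mc V_{k_v})$ vanishes on $\mc V(\calO_E)$ for all finite extensions $E/k_v$, then $\beta\in\Br(\mc V)$.

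\begin{lem}[Capture in a nonisotrivial family]\label{nonisotrivial}
Let $f:Y\to X$ be a nonisotrivial family of curves of genus at least $2$, embedded in its Jacobian $J$ by a section. Every cohomological section $\tau$ is captured.
\end{lem}

\begin{proof}
By the theorem of Manin and Grauert \cite{Gra}, $f$ has finitely many sections over $\ov k$. We show that their union $Z$ captures $\tau$.

\emph{Step 1: for almost all $v$, every section of $f$ modulo $v$ is the reduction of a section over $\ov k$.} Complete $f$ to a morphism $\ov Y\to\ov X$ of smooth projective varieties. On the generic fibre, $\Omega^1_{\ov Y}$ is an extension of the canonical bundle by the trivial one. It is nonsplit because the Kodaira--Spencer class is nonzero. All its nonzero quotient bundles thus have positive degree, so it is ample there \cite[Theorem 2.4]{Har}. Fix an ample line bundle $H$ on $\ov Y$. There are $m\geq1$ and a line bundle $L$ on $\ov X$ such that
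\[\Sym^m\Omega^1_{\ov Y}\otimes H^{-1}\otimes f^*L\]
is generated by its global sections above a dense open subset of $\ov X$. Spread everything out over a ring of $S$-integers. The ampleness and generation properties persist modulo almost all $v$.

A section $s$ modulo $v$ gives a surjection $s^*\Omega^1_{\ov Y}\to\Omega^1_{\ov X}$. Therefore
\[\deg s^*H\le m\deg\Omega^1_{\ov X}+\deg L.\]
The sections satisfying this bound form a scheme of finite type over the $S$-integers, with finite generic fibre. After enlarging $S$, it is finite and its generic fibre is dense. This proves Step 1.

Fix $v\notin S$. Write $\mc Y\subset\mc J\to\mc X$ for the smooth models over $\calO_v$ of $Y\subset J\to X$.

\emph{Step 2: $\tau$ extends to $\hH(\mc X,\mc J)$.} Let $T$ be $\mc X$, or $X_{k_v}$, or a local point of $X$. Brauer classes on $\mc Y_T$ vanish \'etale locally on $T$, since twisted line bundles exist on the geometric fibres by Tsen's theorem and deform without obstruction. The Leray spectral sequence then identifies $H^1(T,\mc J)$, functorially, with the group of classes in $\Br(\mc Y_T)$ vanishing on the given section.

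Let $\beta_n\in\Br(Y_{k_v})$ correspond to the image of $\tau_n$. It vanishes on the fibre over each local point $x$, because $\tau_n(x)$ is a Kummer class. By the theorem of Bright and Newton, it extends to $\mc Y$. Also $\mc J(\mc X)=J(X_{k_v})$, since line bundles extend on the regular scheme $\mc Y$. The Kummer sequence now shows that $\tau_n$ extends to $H^1(\mc X,\mc J[n])$. The extensions are unique because $\mc X$ is normal, so they are compatible as $n$ varies.

\emph{Step 3: the reduction of $\tau$ lies locally on the curve.} Let $K$ be the function field of $\mc X_{\F_v}$, and $\ov\tau\in\hH(K,\mc J)$ the restriction of $\tau$. Let $u$ be a closed point of $\mc X_{\F_v}$. The ring $R=\widehat\calO_{\mc X,u}$ is a power series ring in one variable over an unramified extension of $\calO_v$. By Lang's theorem and Hensel's lemma, $H^1(R,\mc J)=0$. As $\mc J(R)$ is profinite, $\tau|_R$ is a point $a\in\mc J(R)$.

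Every specialization $R\to\calO_E$ takes $a$ into $\mc Y$. By Weierstrass preparation, $a\in\mc Y(R)$. Reducing modulo $v$, we find that $\ov\tau_u$ is a point $a_u\in\mc Y(K_u)$. Its value at $u$ is the reduction of $\tau(x)$, for every integral local point $x$ reducing to $u$.

\emph{Step 4: the $a_u$ come from one section.} We use an argument of Buium and Voloch \cite{BV}. Let $p$ be the characteristic of $K$, and choose a nonzero derivation of $K$. It extends to each $K_u^s$. Let $Y^1\subset J^1$ be the first jet spaces of $\mc Y_K\subset\mc J_K$ along this derivation, and $\nabla$ the jet map. The space $Y^1$ is the complement in $\PP(\Omega^1_{\ov Y}|_{\mc Y_K})$ of the divisor defined by the trivial subbundle. It is affine, by the ampleness in Step 1. The group $J^1$ is an extension of $\mc J_K$ by a vector group, so $pJ^1$ is proper.

Over $K^s$, the class of $\ov\tau$ modulo $p$ comes from a point $a_0\in\mc J(K^s)$. Thus $a_u\in a_0+p\mc J(K_u^s)$. As $\nabla$ is a homomorphism,
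\[\nabla a_u\in Y^1\cap(\nabla a_0+pJ^1).\]
This intersection is affine and proper, hence finite. So all the $a_u$ lie on one finite subscheme of $\mc Y_K$. By Corollary~\ref{finite}, there is $s\in\mc Y(K)$ with $a_u=s$ for all $u$.

By Step 1, $s$ is the reduction of a section in $Z$. The last sentence of Step 3 then shows that $Z$ captures $\tau$.
\end{proof}

These two lemmas give the remaining theorem.

\begin{thm*}[\ref{algebraic}]
Let $\tau$ be a cohomological section of a family $Y\to X$ of curves of genus at least $2$, in a standard embedding. Then either $Y\to X$ has a section, or $Y$ is constant and $\tau$ vanishes on $X_{\ov k}$.
\end{thm*}

\begin{proof}
Recall that $A=R_{X_1/X}J$. The natural map $A_{X_1}\to J$ takes $\tau$ to a cohomological section $\tau_1$ of $Y_{X_1}\subset J$, over the $k_1$-curve $X_1$. If a subscheme captures $\tau_1$, its image in $Y$ captures $\tau$, and there is a section. By Lemmas~\ref{nonisotrivial} and~\ref{product}, we may therefore assume that $Y_{X_1}=C\times_{k_1}X_1$ and that $\tau_1$ comes from $k_1$.

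The curve $C$ has finitely many automorphisms, so the descent datum makes the group $G=\Gal(X_1/X_{k_1})$ act diagonally on $C\times X_1$. For each local field $E$ over $k_1$, the map $X_1(E)\to C(E)$ given by $\tau_1$ is constant. It is also $G$-equivariant, since it comes from $\tau$. If some $g\in G$ acts nontrivially on $C$, then $C^g\times X_1$ captures $\tau_1$, and we are done.

Otherwise $Y_{k_1}\cong C\times X_{k_1}$. The descent datum for $k_1/k$ is then constant along $X$, again by the finiteness of automorphisms. So $Y$ is constant. By our convention $X_1=X_{k_1}$, and $\tau$ corresponds to $\tau_1$ under Shapiro's lemma. As $\tau_1$ comes from $k_1$, the class $\tau$ comes from $k$, and vanishes on $X_{\ov k}$.
\end{proof}

\end{document}
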